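\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\bbZ{\mathbb{Z}}
\def\bbQ{\mathbb{Q}}
\def\bbR{\mathbb{R}}
\def\calP{\mathcal{P}}
\def\calF{\mathcal{F}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Genus positivity of QCSDs]{Genus positivity of quantum cluster scattering diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Outside the skew-symmetric case, quantum theta functions can have negative coefficients in the quantum parameter $v$. We prove that the negative signs disappear, for every skew-symmetrizable exchange matrix, when the coefficients are expanded in $(v-v^{-1})^2$. Up to a possible factor $v+v^{-1}$, each Laurent coefficient of a quantum theta function, and in particular of a quantum cluster monomial, is a polynomial in $(v-v^{-1})^2$ with nonnegative integer coefficients. A parallel result holds for the structure constants, and the expansion variable is optimal. The main step is to show that the imaginary walls of a wild quantum cluster scattering diagram of rank 2 have positive logarithms.
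\end{abstract}
\maketitle

\section{Introduction}

A cluster variable of a quantum cluster algebra \cite{BZ} is a Laurent polynomial in any cluster, with coefficients in $\bbZ[v^{\pm1}]$. At $v=1$ these coefficients are nonnegative for every skew-symmetrizable exchange matrix. This was derived in \cite{GHKK} from the positivity of the walls of the \emph{cluster scattering diagram} (CSD), which also gives the positivity of all \emph{theta functions} and of their structure constants. See \cite{BLM} for generalized cluster algebras. For skew-symmetric matrices these results were lifted to $\bbZ_{\geq0}[v^{\pm1}]$ by Davison \cite{Dav} and Davison--Mandel \cite{DM}, the latter by means of \emph{quantum cluster scattering diagrams} (QCSDs).

For general skew-symmetrizable matrices such a lift is impossible. Negative coefficients occur in quantum greedy elements \cite{LLRZ} and in quantum theta functions \cite{CFM}, already in rank 2. Nakanishi \cite{Nak} traced them to the walls. He showed that a QCSD is nonpositive as soon as two adjacent entries of the skew-symmetrizer do not divide each other, and he asked by what mechanism positivity returns at $v=1$. On the positive side, Tang recently proved positivity for rank 2 greedy elements when one entry divides the other \cite{Tang2}, and for cluster variables in rank 3 \cite{Tang3}.

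In this paper we prove an integral positivity theorem with no condition on the rank or on the skew-symmetrizer. We call $c\in\bbZ[v^{\pm1}]$ \emph{genus positive} if
\begin{align}\label{eq:genus}
c=(v+v^{-1})^{\epsilon}\sum_{g\geq0}n_g\,(v-v^{-1})^{2g}
\qquad(\epsilon\in\{0,1\},\ n_g\in\bbZ_{\geq0}).
\end{align}
The name refers to the Gopakumar--Vafa form of curve counts (see \cite{PT}, and \cite{Bou} for its appearance in quantum scattering). For example, $v^2-1+v^{-2}=1+(v-v^{-1})^2$ is genus positive. Our main result (Theorem \ref{thm:theta} and Corollary \ref{cor:cluster}) is the following.
\begin{quote}
\emph{For every skew-symmetrizable exchange matrix, all Laurent coefficients of all quantum theta functions, and of all quantum cluster monomials, are genus positive.}
\end{quote}
Moreover, each structure constant of the theta functions, divided by its lowest power of $v$, is a polynomial in $v^2-1$ with nonnegative integer coefficients. A coefficient or a structure constant vanishes only if its classical counterpart does. Thus the positivity theorem of \cite{GHKK} is the genus zero part of a positivity that holds in every genus, which answers Nakanishi's question in any rank. The result is sharp: $(v-v^{-1})^2=v^2+v^{-2}-2$ cannot be replaced with $v^2+v^{-2}-\lambda$ for any $\lambda<2$ (Example \ref{ex:sharp}).

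The idea is to allow a second kind of wall element besides the quantum dilogarithms, namely, exponentials of series with positive coefficients. Their scattering is positive for an elementary reason (Section \ref{sec:order}). The difficulty lies in the scattering of two dilogarithms, whose logarithms alternate in sign. We prove that in wild type the alternation cancels on every imaginary ray (Theorem \ref{thm:rank2}). An induction reduces this to one inequality between the Donaldson--Thomas (DT) invariants of a primitive class and of its double, which is proved in Appendix \ref{sec:double}.

We do not settle the conjecture that the coefficients of quantum cluster variables lie in $\bbZ_{\geq0}[v^{\pm1}]$. For cluster variables it is stronger than genus positivity. Example \ref{ex:sharp} shows that it fails, even for an initial cluster variable, if one allows the charts of the QCSD outside the cluster complex.

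\section{Quantum dilogarithm elements and positive cone}

Here we fix the notation and study the cone in which our coefficients will lie.

\subsection{Structure group}
We follow \cite[\S2]{Nak}. Let $N$ be a lattice with a basis $(e_i)$, a skew-symmetric form $\{\cdot,\cdot\}$, and positive integers $\delta_i$ with least common multiple $\delta_0$. Let $N^+$ be the set of nonzero vectors $n=\sum n_ie_i$ with all $n_i\geq0$, and let $\deg n=\sum n_i$. To work with integers, we set
\[
v=q^{1/\delta_0},\quad d_i=\delta_0/\delta_i,\quad \omega=\delta_0\{\cdot,\cdot\},\quad a(n)=\gcd_i\,(d_in_i),\quad \br{k}=v^k-v^{-k}.
\]
In the notation of \cite{Nak}, $a(n)=\delta_0/\delta(n)$. Outside Section \ref{sec:appl}, the $d_i$ may be any positive integers such that $d_i\mid\omega(e_i,e_j)$ for all $j$. We have
\begin{align}\label{eq:a}
a(kn)=ka(n),\qquad a(n)\mid\omega(n,n'),\qquad \gcd(a(n),a(n'))\mid a(n+n').
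\end{align}

We realize the structure group $G$ as the group of series $1+\sum_{n\in N^+}c_ny^n$ with $c_n\in\bbQ(v)$ and $y^ny^{n'}=v^{\omega(n,n')}y^{n+n'}$. The generator $X_n$ of \cite{Nak} becomes $y^n/(q-q^{-1})$. We write $G^{>D}$ for the subgroup supported in degrees $>D$, and $G_n^\parallel$ for the subgroup supported on the ray of $n$. By a \emph{dilogarithm element} we mean
\[
\Psi_a(v^by^n)=\exp\Biggl(\sum_{j\geq1}\frac{(-1)^{j-1}v^{jb}}{j\br{ja}}\,y^{jn}\Biggr)
\qquad(n\in N^+,\ a\mid a(n),\ b\in\bbZ).
\]
The following formulas are in \cite[\S2.3]{Nak}, where the brackets denote symmetric Gaussian binomials. If $\Psi=\Psi_a(v^by^n)$ and $\omega(n,n')=\pm ma$ with $m\geq0$, then
\begin{align}\label{eq:Ad}
\Psi^{\pm1}y^{n'}\Psi^{\mp1}=\sum_{i=0}^m\qbin{m}{i}_{v^a}v^{bi}y^{n'+in}.
\end{align}
As power series in $y$, we have the \emph{fission} formula
\begin{align}\label{eq:fis}
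\Psi_a(y)=\prod_{j=1}^{\ell}\Psi_{\ell a}(v^{a(\ell+1-2j)}y).
\end{align}

\subsection{The cone $\calP$}
Let $\sigma=(v-v^{-1})^2$. Let $\calP$ be the set of linear combinations of the elements $v^j\sigma^g$ ($j\in\bbZ$, $g\geq0$) with coefficients in $\bbQ_{\geq0}$, and let
\[
\calP^+=\{f\in\calP\mid f(1)>0\}\cup\{0\}.
\]
Both sets are closed under sums, products, and the operations $(\psi^kf)(v)=f(v^k)$ for $k\geq1$. We say that $f$ is \emph{bar-invariant} if $f(v^{-1})=f(v)$. For $f\in\bbQ(v)$ we write $f\geq0$ if its expansion in $\bbQ((v^{-1}))$ has nonnegative coefficients.

\begin{lem}\label{lem:cone}
Let $f\in\bbQ[v^{\pm1}]$.
\par (a). Suppose that $f\in\calP\cap\bbZ[v^{\pm1}]$ is bar-invariant, and that its exponents have the same parity. Then $f$ is genus positive.
\par (b). If $g\mid a$ and $f\br{a}/\br{g}\geq0$, then $f\in\calP$.
\par (c). If $f$ is bar-invariant and $f/\sigma\geq0$, then $f\in\calP$.
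\end{lem}
\begin{proof}
(a). The elements $\sigma^g$ and $(v+v^{-1})\sigma^g$ form a $\bbZ$-basis of the bar-invariant part of $\bbZ[v^{\pm1}]$. We have
\[
v^{2j}+v^{-2j}=2+\sigma\frac{\br{j}^2}{\br{1}^2},\qquad
v^{2j+1}+v^{-2j-1}=v+v^{-1}+\sigma\frac{\br{j}\br{j+1}}{\br{1}^2}.
\]
By induction, each $v^j+v^{-j}$ has nonnegative coordinates in this basis. Hence so does $f=(f(v)+f(v^{-1}))/2$.

(b). Put $x=v^{2g}$ and $m=a/g$. Separating the exponents modulo $2g$, we may assume that $f\in\bbQ[x^{\pm1}]$. The coefficients of $F=(1+x+\dots+x^{m-1})f$ are nonnegative and have the same sum on every residue class modulo $m$. So $F$ is a nonnegative combination of sums $\sum_{e\in E}x^e$, where $E$ is a complete residue system, and we may assume that $F$ is one such sum. Then
\[
f/(1-x)=F/(1-x^m)=\sum_{k\geq0}x^{j_k},\qquad j_0<j_1<\cdots,
\]
and there is an integer $c$ with $j_k=c+k$ for large $k$. It follows that $j_k\leq c+k$ for all $k$. Therefore
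\[
f=x^c+(1-x)\sum_k(x^{j_k}-x^{c+k})\in x^c+(1-x)^2\,\bbZ_{\geq0}[x^{\pm1}]\subset\calP.
\]

(c). Write $f=c_0+c_1(v+v^{-1})+\sigma f'$ with a bar-invariant Laurent polynomial $f'$. The series $1/\sigma=v^{-2}+2v^{-4}+\cdots$ and $(v+v^{-1})/\sigma=v^{-1}+3v^{-3}+\cdots$ contain only negative powers. So the coefficients of $f'$ in nonnegative degrees are nonnegative, and $f'\geq0$ by symmetry. The coefficients of $f/\sigma$ in very negative degrees show that $c_0,c_1\geq0$.
\end{proof}

For $n,n'\in N^+$ with $\omega(n',n)>0$, we obtain
\begin{align}\label{eq:Delta}
\Delta(n',n):=\frac{\br{\omega(n',n)}\br{a(n+n')}}{\br{a(n')}\br{a(n)}}\in\calP^+.
\end{align}
Indeed, by \eqref{eq:a} it is enough to prove this with $a(n+n')$ replaced by $g=\gcd(a(n),a(n'))$. Counting zeros at roots of unity shows that the resulting fraction is a Laurent polynomial. Its product with $\br{a(n)}/\br{g}$ is $\geq0$, so Lemma \ref{lem:cone} (b) applies.

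\subsection{Towers}
The next notion compares the coefficients of $y^{Kn}$ for different $K$. It is a positivity condition for the necklace coordinates of \cite{MeRo}.

\begin{defn}
A sequence $(u_K)_{K\geq1}$ in $\bbQ(v)$ is uniquely written as $u_K=\sum_{k\mid K}\psi^{K/k}b_k$. Explicitly, $b_K=\sum_{e\mid K}\mu(e)\psi^eu_{K/e}$ with the M\"obius function $\mu$. We call the $b_k$ the \emph{components} of the sequence. The sequence is a \emph{tower} if all its components lie in $\calP$.
\end{defn}

For instance, $(\psi^Kf)_K$ is a tower for $f\in\calP$. Sums and termwise products of towers are towers; in a product, the components of indices $k$ and $k'$ contribute to the index $\operatorname{lcm}(k,k')$. If $(u_K)$ is a tower and $j\geq1$, then $(u_{jK})_K$ is a tower, because $k\mid jK$ means that $k/\gcd(k,j)$ divides $K$. So is $(u_{K/j})_K$, where $u_{K/j}=0$ for $j\nmid K$.

\begin{lem}\label{lem:tower}
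The following sequences are towers.
\par (a). $u_K=\dfrac{\br{K^2w}}{K\br{Kw}}$, where $w\geq1$.
\par (b). $u_K=\dfrac{\br{Kg}}{\br{Ka}}\displaystyle\qbin{Km}{Ki}_{v^d}$, where $m\geq1$, $0\leq i\leq m$, $a\mid md$, and $g=\gcd(a,id)$.
\end{lem}
\begin{proof}
(a). Fix $K$, and put $x=v^{Kw}$ and $[k]=(x^k-x^{-k})/(x-x^{-1})$. Then $b_K=\sum_{ek=K}\mu(e)[k]/k$. We use the Chebyshev expansions
\begin{align*}
\frac{[k]}{k}&=\sum_{g\geq0}\frac{\prod_{i=1}^g(k^2-i^2)}{(2g+1)!}\,(x^{1/2}-x^{-1/2})^{2g},\\
\frac{[k]}{k}&=\sum_{g\geq0}\frac{\prod_{i=1}^g(k^2-(2i-1)^2)}{4^g(2g+1)!}\,(x-x^{-1})^{2g}\qquad(k\text{ odd}).
\end{align*}
Take the first one if $K$ is even and the second one if $K$ is odd, so that the powers on the right lie in $\calP$. Let $c_g(k)\geq0$ be the $g$th coefficient. We have $c_0(k)=1$ and $\sum_{e\mid K}\mu(e)\geq0$. For $g\geq1$, the ratio $c_g(k)/k^2$ is nondecreasing in $k$. Hence
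\[
\sum_{e\mid K}\mu(e)c_g(K/e)\geq c_g(K)\Bigl(1-\sum_{e\geq2}e^{-2}\Bigr)\geq0.
\]

(b). The polynomial $\br{id}\qbin{m}{i}_{v^d}$ is divisible by $\br{md}$. So $\qbin{m}{i}_{v^d}$ vanishes when $v^{2a}=1$ and $v^{2g}\neq1$, and $u_1$ is a Laurent polynomial. The same applies to every $u_K$, hence to
\[
b_K=\frac{\br{Kg}}{\br{Ka}}\sum_{e\mid K}\mu(e)\qbin{Km/e}{Ki/e}_{v^{de}}.
\]
A symmetric Gaussian binomial counts binary words by the number of subwords $10$ minus the number of subwords $01$. Raising a word to its $e$th power multiplies this statistic by $e$. Thus the last sum counts the words that are not proper powers, and it is $\geq0$. Now apply Lemma \ref{lem:cone} (b).
\end{proof}

\section{Ordering of products}\label{sec:order}

We introduce two classes of logarithms and show that reordering a product preserves each of them.

\subsection{Positive and bosonic series}
\begin{defn}
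A series $X=\sum_{n\in N^+}x_ny^n/\br{a(n)}$ is \emph{positive} if $x_n\in\calP^+$ for all $n$. It is \emph{bosonic} if $(Kx_{Kn})_K$ is a tower for every $n\in N^+$.
\end{defn}

Both classes are closed under sums. By the closure properties of towers, the series
\begin{align}\label{eq:bos}
\sum_{K\geq1}\frac{u_K}{K\br{Kg}}\,y^{Kn}
\end{align}
is bosonic whenever $(u_K)$ is a tower and $g\mid a(n)$. The simplest case $u_K=1$ is the logarithm of a dilogarithm element with its signs removed.

\begin{rem}\label{rem:funct}
Let $\varphi\colon N\to N'$ be a homomorphism that preserves $\omega$, with $\varphi(e_i)\in N'^+$ and $d_i\mid a(\varphi(e_i))$. Then $a(n)\mid a(\varphi(n))$. Hence, for any linear $\beta\colon N\to\bbZ$, the substitution $y^n\mapsto v^{\beta(n)}y^{\varphi(n)}$ preserves dilogarithm elements, positive series, and bosonic series.
\end{rem}

\subsection{Ordering lemma}
In the rest of this section, all series are supported on a fixed \emph{planar} cone. By this we mean a convex cone in $N^+$ with a linear map $\pi$ to $\bbR_{\geq0}^2\setminus\{0\}$ such that $\omega(n',n)$ has the sign of $\det(\pi(n),\pi(n'))$. The \emph{slope} of $n$ is that of $\pi(n)$. A pair $g'g$ with $g'\in G_{n'}^\parallel$ and $g\in G_n^\parallel$ is \emph{anti-ordered} if $\omega(n',n)>0$. A product is \emph{ordered} if it has no such pair, that is, if the slopes weakly increase from left to right.

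By induction on the degree, every $g\in G$ supported on the cone is uniquely an ordered product of factors $\exp Z_\lambda$, with $Z_\lambda$ supported on the slope $\lambda$. We put $Z(g)=\sum_\lambda Z_\lambda$. Let $\ord g$ be the lowest degree in $\log g$. For an anti-ordered pair, the ordered factorization has the form
\begin{align}\label{eq:exch}
g'g\equiv g\,h_1\cdots h_k\,g'\mod G^{>D},
\end{align}
where each $h_i$ is supported on a ray and $\ord h_i\geq\ord g+\ord g'$. The following is a variant of the ordering lemma in \cite[Part III]{NakBook}.

\begin{lem}\label{lem:sort}
Fix $D$. Let $\calF$ be a set of elements, each supported on a ray. Suppose that the $h_i$ in \eqref{eq:exch} can be chosen in $\calF$ whenever $g,g'\in\calF$. Then, modulo $G^{>D}$, any finite product of elements of $\calF$ equals an ordered product of elements of $\calF$.
\end{lem}
\begin{proof}
Apply \eqref{eq:exch} repeatedly to the leftmost adjacent anti-ordered pair, and drop trivial factors. Let $I_j$ be the number of anti-ordered pairs, adjacent or not, whose orders add up to $j$. A step applied to a pair of total order $j$ lowers $I_j$ and does not change $I_1,\dots,I_{j-1}$. So $(I_1,\dots,I_{2D})$ decreases lexicographically, and the process stops.
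\end{proof}

\subsection{Exchange with an exponential}
Part (a) below uses the square-zero method of \cite{GPS}, whose quantum version is in \cite{FS,Man}.

\begin{prop}\label{prop:exp}
Let $X$ and $X'$ be positive (resp.\ bosonic).
\par (a). The series $Z(e^{X'}e^X)$ is positive (resp.\ bosonic).
\par (b). Let $\Psi=\Psi_d(v^by^{n'})$ be a dilogarithm element, and suppose that $\pm\omega(n',n)>0$ on the support of $X$. Then $\Psi^{\pm1}X\Psi^{\mp1}$ is positive (resp.\ bosonic).
\end{prop}
\begin{proof}
(a). Consider the part of $Z(e^{X'}e^X)$ of degree $p'$ in $X'$ and degree $p$ in $X$, and let $m=p'+p$. Take central variables $\varepsilon_i$ with $\varepsilon_i^2=0$. This part is $1/(p'!\,p!)$ times the coefficient of $\varepsilon_1\cdots\varepsilon_m$ in $Z(e^{\varepsilon_1X_1}\cdots e^{\varepsilon_mX_m})$, where $X_i=X'$ for $i\leq p'$ and $X_i=X$ otherwise. The coefficient is multilinear in the $X_i$, so we first compute it for monomials $X_i=y^{n_i}$.

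For nonconstant monomials $\varepsilon,\varepsilon'$ in the $\varepsilon_i$, the relation \eqref{eq:exch} reads
\[
e^{\varepsilon'y^{n'}}e^{\varepsilon y^n}
=e^{\varepsilon y^n}\,e^{\varepsilon\varepsilon'\br{\omega(n',n)}y^{n+n'}}\,e^{\varepsilon'y^{n'}}.
\]
Hence the process of Lemma \ref{lem:sort} gives a sum over a finite multiset of binary trees with leaves $n_1,\dots,n_m$. Each node merges two vectors $n',n$ with $\omega(n',n)>0$ and carries the factor $\br{\omega(n',n)}$. The multiset depends only on the signs of $\omega$. In particular, it does not change when all $n_i$ are multiplied by $K$.

Now restore the coefficients $x^{(i)}_{n_i}/\br{a(n_i)}$ of $X_i$, and let $\nu=\sum n_i$. A tree contributes $zy^\nu/\br{a(\nu)}$, where
\[
z=\prod_{i=1}^mx^{(i)}_{n_i}\prod_{\text{nodes}}\Delta(n',n).
\]
By \eqref{eq:Delta}, this proves the positive case. For the bosonic case, collect the dilations $(Kn_1,\dots,Kn_m)$ of a sequence that is not itself a proper dilation. A tree has $m-1$ nodes, so its contributions $z_K$ satisfy
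\[
Kz_K=\prod_{i=1}^m\bigl(Kx^{(i)}_{Kn_i}\bigr)\prod_{\text{nodes}}\frac{\br{K^2\omega(n',n)}}{K\br{K\omega(n',n)}}\,\psi^K\Delta(n',n).
\]
This is a tower by Lemma \ref{lem:tower} (a).

(b). Let $|\omega(n',n)|=md$, $a=a(n)$, and $g=\gcd(a,id)$. By \eqref{eq:a}, we have $a\mid md$ and $g\mid a(n+in')$. By \eqref{eq:Ad}, the pair $(Kn,Ki)$ contributes
\[
\frac{u_K}{K\br{Kg}}\,y^{K(n+in')},\qquad
u_K=Kx_{Kn}\cdot v^{Kbi}\cdot\frac{\br{Kg}}{\br{Ka}}\qbin{Km}{Ki}_{v^d}.
\]
Both cases follow from Lemma \ref{lem:tower} (b).
\end{proof}

\begin{cor}\label{cor:exch}
Let $g'g$ be an anti-ordered pair. Suppose that one factor has a positive (resp.\ bosonic) logarithm, and that the other is of the same kind or is a dilogarithm element. Then the $h_i$ in \eqref{eq:exch} can be chosen with positive (resp.\ bosonic) logarithms.
\end{cor}
\begin{proof}
For two exponentials this is Proposition \ref{prop:exp} (a). Otherwise write $\Psi e^X=\exp(\Psi X\Psi^{-1})\Psi$ or $e^X\Psi=\Psi\exp(\Psi^{-1}X\Psi)$. Apply (b), and then (a) with $X'=0$.
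\end{proof}

\section{Quantum cluster scattering diagrams of rank 2}\label{sec:rank2}

It remains to exchange two dilogarithm elements. Let $N=\bbZ^2$, $w=\omega(e_2,e_1)>0$, and $\ell_i=w/d_i$. Put $\Psi_{(i)}=\Psi_{d_i}(y^{e_i})$. For primitive $n=(r,s)\in N^+$, define $g_n\in G_n^\parallel$ by the ordered factorization
\begin{align}\label{eq:rank2}
\Psi_{(2)}\Psi_{(1)}=\prod_n^{\longrightarrow}g_n.
\end{align}

\subsection{Real and imaginary rays}
The reflections $\rho_1(r,s)=(\ell_1s-r,s)$ and $\rho_2(r,s)=(r,\ell_2r-s)$ preserve $a(n)$. We recall the usual mutation invariance.

\begin{lem}\label{lem:refl}
Let $n\neq e_i$. If $\rho_in\notin N^+$, then $g_n=1$. Otherwise $g_{\rho_in}$ is obtained from $g_n$ by replacing $y^n$ with $y^{\rho_in}$.
\end{lem}
\begin{proof}
By \eqref{eq:Ad}, the product $\prod_{n\neq e_1}g_n=\Psi_{(1)}^{-1}\Psi_{(2)}\Psi_{(1)}$ is a power series in $Y=\sum_j\qbin{\ell_1}{j}_{v^{d_1}}y^{(j,1)}$. So it is supported on the cone $0\leq r\leq\ell_1s$. On this cone, $y^n\mapsto y^{\rho_1n}$ is an anti-automorphism that fixes $Y$ and reverses the slopes. The claim follows from the uniqueness of the factorization. The case $i=2$ is symmetric.
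\end{proof}

Apply reflections to $n$ as long as they lower the degree. If $g_n\neq1$, we arrive either at some $e_i$ or in the \emph{fundamental domain}
\begin{align}\label{eq:fund}
2r\leq\ell_1s,\qquad 2s\leq\ell_2r.
\end{align}
We call $n$ \emph{real} in the first case and \emph{imaginary} in the second. For real $n$ we have $g_n=\Psi_{a(n)}(y^n)$. Imaginary vectors exist only if $\ell_1\ell_2\geq4$.

In type $A_2^{(2)}$, where $\{\ell_1,\ell_2\}=\{1,4\}$, every $g_n$ is a product of dilogarithm elements, finite in each degree. Indeed, by \cite[Theorem A.7]{Nak}, the only imaginary factor is
\begin{align}\label{eq:A22}
g_n=\Psi_a(y^n)\prod_{p\geq0}\Psi_{2^pa}(v^{-2^pa}y^{2^pn})\Psi_{2^pa}(v^{2^pa}y^{2^pn}),\qquad a=a(n).
\end{align}
In all other types we have the following result.

\begin{thm}\label{thm:rank2}
Suppose that $\{\ell_1,\ell_2\}\neq\{1,4\}$. Then $\log g_n$ is bosonic and positive for every imaginary $n$.
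\end{thm}

\subsection{Fission}\label{subsec:fis}
Let $N'$ be the lattice with the basis $e_{ij}$ ($i=1,2$; $1\leq j\leq\ell_i$), and define $\pi\colon N'\to N$ by $e_{ij}\mapsto e_i$. We give $N'$ the pullback of $\omega$ and set all $d_{ij}=w$. Then $N'^+$ is planar. Let $g'_n$ be the factor of the slope of $n$ in the ordered factorization of
\begin{align}\label{eq:split}
\prod_{j=1}^{\ell_2}\Psi_w(y^{e_{2j}})\prod_{j=1}^{\ell_1}\Psi_w(y^{e_{1j}}).
\end{align}
It is invariant under the group $W=S_{\ell_1}\times S_{\ell_2}$ that permutes the indices $j$. Put $\alpha_{ij}=v^{d_i(\ell_i+1-2j)}$ and $\alpha^\nu=\prod\alpha_{ij}^{\nu_{ij}}$. By \eqref{eq:fis}, the \emph{specialization} $y^\nu\mapsto\alpha^\nu y^{\pi(\nu)}$ sends $g'_n$ to $g_n$.

\begin{lem}\label{lem:orbit}
For $\nu\in N'^+$, let $M_\nu$ be the average of $\alpha^{\nu'}$ over the $W$-orbit of $\nu$. Then $R_\nu:=M_\nu\br{a(\pi(\nu))}/\br{w}$ lies in $\calP$.
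\end{lem}
\begin{proof}
Let $\pi(\nu)=(n_1,n_2)$ and $g=\gcd(w,d_1n_1,d_2n_2)$. Suppose that $v^{2w}=1$ and $v^{2g}\neq1$. Then $v^{2d_in_i}\neq1$ for some $i$. Multiplication by $v^{2d_i}$ permutes $\alpha_{i1},\dots,\alpha_{i\ell_i}$, and $M_\nu$ is symmetric and homogeneous of degree $n_i$ in them. So $M_\nu$ vanishes at $v$. (This vanishing argument is also used in \cite[Lemma 2.1]{Tang2}.) Thus $M_\nu\br{g}/\br{w}$ is a Laurent polynomial. It lies in $\calP$ by Lemma \ref{lem:cone} (b), and $g\mid a(\pi(\nu))$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rank2}}
Write $\log g_n$ in the form \eqref{eq:bos} with $g=a(n)$, and let $b_k(n)$ be the components of the sequence $(u_K)$. The next lemma is proved in Appendix \ref{sec:double}.

\begin{lem}\label{lem:double}
Under the assumptions of Theorem \ref{thm:rank2}, $b_1(n)$ has a positive value at $v=1$, $b_2(n)$ is bar-invariant, and $b_2(n)/\sigma\geq0$.
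\end{lem}

We prove the following by induction on $D$, simultaneously for all $(d_1,d_2,w)$ with $\{\ell_1,\ell_2\}\neq\{1,4\}$:
\[
b_k(n)\in\calP\quad\text{for all imaginary $n$ and all $k$ with $k\deg n\leq D$.}
\]
There is nothing to prove for $D=1$. We work modulo degrees $>D$.

\smallskip
\emph{Step 1. Ordering \eqref{eq:split}.} Let $\calF$ consist of the following elements for $N'$:
\begin{itemize}
\item[(i)] $\Psi_w(y^\nu)$, where $\pi(\nu)$ is \emph{primitive} in $\bbZ^2$;
\item[(ii)] $e^X$, where $X$ is bosonic and supported on a ray.
\end{itemize}
We check the hypothesis of Lemma \ref{lem:sort}. By Corollary \ref{cor:exch}, only an anti-ordered pair $\Psi_w(y^{\nu'})\Psi_w(y^\nu)$ needs attention. Let $\ell=\det(\pi(\nu),\pi(\nu'))$. The exchange is the image of \eqref{eq:rank2}, with $d_1=d_2=w$ and $\ell_1=\ell_2=\ell$, under $(r,s)\mapsto r\nu+s\nu'$.

Let $(r,s)$ be real. Then $\ell\mid r$ or $\ell\mid s$, since the reflections act modulo $\ell$ by sign changes. Suppose that a prime $p$ divides $r\pi(\nu)+s\pi(\nu')$. If $p\nmid\ell$, then $p$ divides both $r$ and $s$. If $p\mid\ell$, then $p$ divides exactly one of $r$ and $s$, and hence it divides $\pi(\nu)$ or $\pi(\nu')$. Both cases are impossible. So the real factors are of type (i).

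If $\deg\nu=\deg\nu'=1$, then $\ell=1$ and there is no imaginary factor; the exchange is the pentagon relation. Otherwise $\deg(r\nu+s\nu')>r+s$ for $r,s\geq1$. So only components of degree at most $D-1$ of the imaginary factors matter. By the induction hypothesis and Remark \ref{rem:funct}, these factors are of type (ii) modulo degrees $>D$.

Lemma \ref{lem:sort} now gives
\begin{align}\label{eq:step1}
\log g'_n\equiv E+\sum_{\nu\in I}\log\Psi_w(y^\nu),
\end{align}
where $E$ is bosonic and $I$ is a finite multiset of vectors with $\pi(\nu)=n$. The point is that no dilogarithm element lies over a proper multiple of $n$.

\smallskip
\emph{Step 2. Specialization.} The left side of \eqref{eq:step1} is $W$-invariant, so we may average the right side over $W$ before we specialize. This operation acts by
\[
\sum_K\frac{u_K}{K\br{Kw}}\,y^{K\nu}\ \longmapsto\ \sum_K\frac{u_K\,\psi^KR_\nu}{K\br{Ka(\pi(\nu))}}\,y^{K\pi(\nu)}.
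\]
The series $E$ is a sum of series as on the left, with $\nu$ primitive in $N'$ and $(u_K)$ a tower. By Lemma \ref{lem:orbit}, its image is bosonic. Let $b'_k\in\calP$ be the components of the image. The remaining terms of \eqref{eq:step1} contribute the sequence $(-1)^{K-1}\psi^KR$, where $R=\sum_{\nu\in I}R_\nu\in\calP$. Its components are $R,\,-2\psi^2R,\,0,\,0,\dots$. Therefore, for $k\deg n\leq D$,
\[
b_1(n)=b'_1+R,\qquad b_2(n)=b'_2-2\psi^2R,\qquad b_k(n)=b'_k\quad(k\geq3).
\]
So $b_k(n)\in\calP$ for $k\neq2$, and $b_2(n)$ is a Laurent polynomial. Lemmas \ref{lem:double} and \ref{lem:cone} (c) give $b_2(n)\in\calP$. This completes the induction.

Thus $\log g_n$ is bosonic. Since $u_K-\psi^Kb_1(n)\in\calP$, and $b_1(n)$ has a positive value at $v=1$, it is also positive. \qed

\section{Application to positivity of quantum theta functions}\label{sec:appl}

We return to an arbitrary rank. Let $\mathfrak D$ be a QCSD \cite[\S3.1]{Nak}. It is the consistent scattering diagram in $M_\bbR=\operatorname{Hom}(N,\bbR)$, unique up to equivalence, whose incoming walls are $(e_i^\perp,\Psi_{d_i}(y^{e_i}))$. A wall with normal vector $n$ is incoming if it contains $p^*(n)=\{\cdot,n\}$.

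\subsection{Structure of walls}
For a general point $\xi\in n^\perp$, let $g_\xi\in G_n^\parallel$ be the product of the elements of all walls through $\xi$.

\begin{thm}\label{thm:wall}
For any $D$ and any general $\xi\in n^\perp$, the element $g_\xi$ is congruent modulo $G^{>D}$ to a product in $G_n^\parallel$ of finitely many dilogarithm elements and the exponential of a positive series.
\end{thm}
\begin{proof}
Call an element with this property \emph{$D$-admissible}. Let $\calF$ consist of the dilogarithm elements and the exponentials of positive series supported on rays. On any planar cone, $\calF$ satisfies the hypothesis of Lemma \ref{lem:sort}. For two dilogarithm elements this follows from Theorem \ref{thm:rank2}, \eqref{eq:A22}, and Remark \ref{rem:funct}. The other cases are Corollary \ref{cor:exch}.

We argue by induction on $D$ and work modulo $G^{>D}$. Move $\xi$ along the half-line $\xi+\tau p^*(n)$ ($\tau\geq0$) inside $n^\perp$. For large $\tau$, every wall through this point is incoming, so the element there is $1$ or $\Psi_{d_i}(y^{e_i})$. By consistency, the element can change only where the half-line crosses a hyperplane $n'^\perp$ with $\deg n'\leq D$.

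Since $\xi$ is general, the normal vectors of the walls through such a crossing point lie in the plane spanned by $n$ and $n'$. Since the crossing is transversal, $\omega(n',n)\neq0$. Near this point, each hyperplane $\nu^\perp$ with $\nu$ in the plane is divided into two halves. Let $g_\nu^{\rm in}$ be the element on the half toward $p^*(\nu)$, and let $g_\nu^{\rm out}$ be the element on the other half. Consistency says that the product of the $g_\nu^{\rm in}$, taken by decreasing slope, equals the ordered product of the $g_\nu^{\rm out}$.

By induction, each $g_\nu^{\rm in}$ is $D$-admissible up to a central factor of degree $D$ on the ray of $\nu$. For $\nu$ not parallel to $n$, this factor has no influence on $g_n^{\rm out}$. Hence, by Lemma \ref{lem:sort} and the uniqueness of the factorization, $g_n^{\rm out}$ is $D$-admissible if $g_n^{\rm in}$ is. Going back from large $\tau$ to $\tau=0$ finishes the proof.
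\end{proof}

We also need three properties of the elements $g_\xi$.
\begin{itemize}
\item[(P1)] \emph{Integrality.} Each $g_\xi$ is a product of integer powers of dilogarithm elements \cite[Proposition 4.3]{Nak}.
\item[(P2)] \emph{Bar-invariance.} Each $\log g_\xi$ is fixed by the Lie algebra automorphism $v\mapsto v^{-1}$, $y^n\mapsto-y^n$.
\item[(P3)] \emph{Parity.} Each $g_\xi$ is fixed by the algebra automorphism $v\mapsto-v$, $y^n\mapsto(-1)^{\epsilon(n)}y^n$, where $\epsilon(n)=\sum_id_in_i+\sum_{i<j}\omega(e_i,e_j)n_in_j$.
\end{itemize}
The last two follow from the uniqueness of $\mathfrak D$, because both automorphisms fix the incoming walls.

\subsection{Theta functions}
We use the principal $x$-representation \cite[\S4]{Nak}, extended to all normalized monomials $x^m$ with $m\in\tilde M^\circ$. Let $n\cdot m$ be $\delta_0$ times the canonical pairing. It is an integer divisible by $a(n)$. The Lie algebra of $G$ acts by
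\begin{align}\label{eq:act}
y^n(x^m)=\br{n\cdot m}\,x^{m+\tilde p^*(n)},
\end{align}
and dilogarithm elements act by the analog of \eqref{eq:Ad}.

We recall the following from \cite[\S2]{Man} and \cite[\S3]{DM}. A \emph{broken line} is a piecewise linear path whose segments carry monomials, the first one being $x^m$. At a bend at $\xi\in n^\perp$, the monomial $cx^{m'}$ is replaced with a term of $g_\xi^{\pm1}(cx^{m'})$, where $\pm$ is the sign of $n\cdot m'$. For a general point $Q$, the theta function $\vartheta_{Q,m}$ is the sum of the last monomials of the broken lines that end at $Q$. The expansions at different points are related by path-ordered products. The structure constant of $\vartheta_m$ in $\vartheta_{m_1}\vartheta_{m_2}$ is the coefficient of $x^m$ in $\vartheta_{Q,m_1}\vartheta_{Q,m_2}$, for $Q$ sufficiently close to the image of $m$ in $M_\bbR$.

\begin{thm}\label{thm:theta}
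The following hold for every QCSD.
\par (a). Every coefficient of every $\vartheta_{Q,m}$ is genus positive.
\par (b). Let $c\neq0$ be such a coefficient or a structure constant, and let $v^k$ be its lowest power of $v$. Then $c\in\calP$, and $v^{-k}c$ is a polynomial in $v^2-1$ with nonnegative integer coefficients.
\par (c). A coefficient or a structure constant is zero if and only if its classical counterpart is zero. In particular, $\vartheta_{Q,m}$ is a Laurent polynomial if and only if the classical theta function is.
\end{thm}
\begin{proof}
Consider a bend. By \eqref{eq:Ad}, a dilogarithm factor of $g_\xi^{\pm1}$ produces coefficients in $\bbZ_{\geq0}[v^{\pm1}]$. By \eqref{eq:act}, a term $\pm x_ny^n/\br{a(n)}$ in the logarithm of the remaining factor produces $x_n\br{|n\cdot m'|}/\br{a(n)}$. This lies in $\calP^+$ by Theorem \ref{thm:wall}. Hence all coefficients and structure constants lie in $\calP^+$. Their values at $v=1$ are the classical ones, which proves (c).

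By (P1), they lie in $\bbZ[v^{\pm1}]$. By (P3) and \eqref{eq:act}, all exponents of $v$ in the coefficient of $x^{m+\tilde p^*(n)}$ in $\vartheta_{Q,m}$ are congruent to $\epsilon(n)+n\cdot m$ modulo 2. Since $\epsilon(n+n')\equiv\epsilon(n)+\epsilon(n')+\omega(n,n')$, the exponents in a structure constant also have a common parity. By (P2), the coefficients of $\vartheta_{Q,m}$ are bar-invariant. So (a) follows from Lemma \ref{lem:cone} (a).

For (b), write $c$ as a positive combination of elements $v^j\sigma^g=v^{j-2g}(v^2-1)^{2g}$. The lowest terms cannot cancel, so $j-2g\in k+2\bbZ_{\geq0}$ for each of them. Now substitute $v^2=1+(v^2-1)$.
\end{proof}

\subsection{Cluster monomials}
\begin{cor}\label{cor:cluster}
Consider any quantum cluster algebra in the sense of \cite{BZ}, and let $v$ be the parameter $q^{1/2}$ there. Expand a cluster monomial in the normalized Laurent monomials of any cluster. Then every coefficient is genus positive, and the support is the same as for $v=1$.
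\end{cor}
\begin{proof}
The coefficients are those of quantum $F$-polynomials, and they depend only on the exchange matrix and the $d_i$ \cite{Tran}. A common factor of the $d_i$ only replaces $v$ with a power of $v$, which preserves genus positivity by Lemma \ref{lem:cone} (a). So we may use the principal $x$-representation, with the given cluster as the initial one. It suffices to show that cluster monomials are theta functions.

We use the following classical facts \cite{GHKK}, \cite[Part III]{NakBook}. The $g$-vector cone of each seed is a chamber of the CSD. Its facets have primitive normal vectors $n$, which are the $c$-vectors up to sign, and the wall element on such a facet is the classical limit of $\Psi_{a(n)}(y^n)$. If $Q$ lies in the cone and $m$ is the $g$-vector of a cluster monomial of the seed, then the classical theta function is $x^m$.

In the product of Theorem \ref{thm:wall}, each nontrivial factor has a logarithm whose lowest term has a positive classical limit. So such a product is trivial if its classical limit is trivial. Hence the cones are chambers of $\mathfrak D$ as well.

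On a facet, the classical logarithm is $(y^n-y^{2n}/4+\cdots)/a(n)$, where we multiply by $\br{1}$ before taking the limit. The negative coefficient forces a factor $\Psi_a(v^by^n)$ of $g_\xi$, and the coefficient of $y^n$ forces $a=a(n)$. The other factors then have a trivial classical limit, so they are trivial. Finally, $b=0$ by (P2). Thus $g_\xi=\Psi_{a(n)}(y^n)$.

By the Fock--Goncharov decomposition of quantum mutations \cite{FG,KN}, \cite[\S4.2]{Nak}, the cluster monomial with $g$-vector $m$ is the image of $x^m$ under the product of these dilogarithm elements along the mutation sequence. This is the path-ordered product from its cone to the initial cone. By Theorem \ref{thm:theta} (c), we have $\vartheta_{Q,m}=x^m$ in its cone. So the cluster monomial is $\vartheta_m$.
\end{proof}

\subsection{Sharpness}
\begin{ex}\label{ex:sharp}
Let $a,b\geq2$ be coprime. Choose $A>ab$ with $a\mid A$ and $b\mid A+1$. Consider the rank 3 data
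\[
(d_1,d_2,d_3)=(a,b,1),\quad\omega(e_2,e_1)=ab,\quad\omega(e_1,e_3)=A,\quad\omega(e_3,e_2)=A+1.
\]
Let $n=(1,1,1)$, and discard all $y^\nu$ with some $\nu_i\geq2$. In the coordinates dual to the $e_i$, the vector $p^*(n)$ is a positive multiple of $(A-ab,\,ab-A-1,\,1)$.

Start the half-line in the proof of Theorem \ref{thm:wall} at $\xi=(2,-1,-1)$. It meets only one other relevant hyperplane, along $e_3^\perp\cap n^\perp$, at a point with $\xi_1>0>\xi_2$. There the walls of $e_3$ and $e_1+e_2$ meet. Their coefficients are $1/\br{1}$ and $\br{ab}/(\br{a}\br{b})$, and $\omega(e_3,e_1+e_2)=1$. Hence $\log g_\xi=\br{ab}\,y^n/(\br{a}\br{b})$.

Let $x^m=x_3$ be the third initial cluster variable, so that $n\cdot m=1$. A straight path from the positive chamber to $Q$ crosses $\nu^\perp$ only if $Q(\nu)<0$. So $x^{m+\tilde p^*(n)}$ does not occur in $\vartheta_{Q,m}$ when $Q(n)>0$. Just after crossing $n^\perp$ at $\xi$, its coefficient is therefore
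\[
c=\frac{\br{1}\br{ab}}{\br{a}\br{b}}.
\]
We draw two conclusions.

(a). For $(a,b,A)=(2,3,8)$ we get $c=v^2-1+v^{-2}$. So an initial cluster variable can have a negative coefficient in a chart of the QCSD. Positivity in powers of $v$ for cluster variables, if it holds, must depend on both seeds being cluster seeds.

(b). As a polynomial in $v^2+v^{-2}$, the coefficient $c$ vanishes at $2\cos(2\pi/ab)$. So it has a negative coefficient in the variable $v^2+v^{-2}-\lambda$ whenever $\lambda<2\cos(2\pi/ab)$. Letting $ab\to\infty$ shows that the value $\lambda=2$ in Theorem \ref{thm:theta} (a) cannot be lowered.
\end{ex}

\appendix
\section{Proof of Lemma \ref{lem:double}}\label{sec:double}

By Lemma \ref{lem:refl}, we may assume that $n=(r,s)$ satisfies \eqref{eq:fund}. Write $g_n=1+A_1y^n+A_2y^{2n}+\cdots$, and set
\[
V_1=A_1,\qquad V_2=A_2-\tfrac12(A_1^2-\psi^2A_1),\qquad\Omega_i=\br{w}V_i.
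\]
Then
\begin{align}\label{eq:b12}
b_1(n)=\br{a(n)}V_1,\qquad b_2(n)=2\br{2a(n)}\,(V_2-\psi^2V_1).
\end{align}

\subsection{Quiver moduli}
Regard $\nu\in N'^+$ as a dimension vector of the quiver with one arrow from each $e_{1j}$ to each $e_{2j'}$. Let $\chi$ be its Euler form. A representation is semistable if no subrepresentation has a larger ratio of total source dimension to total sink dimension. Let $P_\nu=\sum_i\dim H^{2i}\cdot v^{-2wi}$, where $H^*$ is the rational cohomology of the stack of semistable representations of dimension $\nu$. We use two known results.

\begin{itemize}
\item[(Q1)] The Harder--Narasimhan stratification is equivariantly perfect \cite{Kir,Rei}. Consequently $H^*$ is generated by the Chern classes of the tautological bundles, and
\[
g'_n=1+\sum_{\pi(\nu)\in\bbZ_{>0}n}v^{-w\chi(\nu,\nu)}P_\nu\,y^\nu.
\]
\item[(Q2)] For an acyclic quiver and a slope on which the Euler form is symmetric, each DT invariant $\Omega_\nu$ is either zero or the centered Poincar\'e polynomial of the intersection cohomology of the semistable moduli space \cite{MR}. In particular, it is a bar-invariant element of $\bbZ_{\geq0}[v^{\pm w}]$.
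\end{itemize}
For $\pi(\nu)=n$, the number $\chi(\nu,\nu)\equiv r+s+rs$ is odd. Hence, over $n$ and $2n$, the definition of the DT invariants reads
\[
\log g'_n=\sum_{\pi(\nu)=n}\Bigl(\frac{\Omega_\nu}{\br{w}}y^\nu-\frac{\psi^2\Omega_\nu}{2\br{2w}}y^{2\nu}\Bigr)+\sum_{\pi(\nu)=2n}\frac{\Omega_\nu}{\br{w}}y^\nu+\cdots.
\]
It follows that $\Omega_i=\sum_{\pi(\nu)=in}\Omega_\nu\alpha^\nu$ for $i=1,2$. These are Laurent polynomials with nonnegative coefficients. They are bar-invariant by the $W$-symmetry. So $b_2(n)$ is bar-invariant.

\subsection{Leading terms}
Put $\kappa(r,s)=wrs-d_1r^2-d_2s^2$, $\kappa=\kappa(n)$, and $t=v^{-2}$.

\begin{lem}\label{lem:lead}
We have $A_1\in v^\kappa(1+t\bbZ[[t]])$ and $A_2\in v^{4\kappa}\bbZ[[t]]$. Moreover, $A_2-v^{3\kappa}A_1\geq0$.
\end{lem}
\begin{proof}
For any $n'$, the coefficient of $y^{n'}$ on the left side of \eqref{eq:rank2} lies in $v^{\kappa(n')}(1+t\bbZ[[t]])$. By (Q1), all coefficients on the right side are $\geq0$. So each contribution to $y^{n'}$ from the right side lies in $v^{\kappa(n')}\bbZ[[t]]$.

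A contribution to $y^n$ other than $A_1$ has a first factor of class $n'=(r',s')$ and a remaining part of class $n''=(r'',s'')$, where $r',s''>0$ and
\[
s'/r'<s/r\leq\ell_2/2,\qquad r''/s''<r/s\leq\ell_1/2.
\]
Its degree in $v$ is at most
\[
\kappa(n')+\kappa(n'')+\omega(n',n'')=\kappa-2(wr's''-d_1r'r''-d_2s's'')<\kappa.
\]
This proves the first sentence.

To $\nu\in N'^+$ attach the sets $B_i(\nu)=\{k\ell_i+j\mid1\leq j\leq\ell_i,\ 0\leq k<\nu_{ij}\}$ of positive integers. The exponent of the monomial $v^{-w\chi(\nu,\nu)}\alpha^\nu$ is
\[
e(\nu)=w\,|B_1(\nu)|\,|B_2(\nu)|-\sum_{i=1,2}d_i\sum_{p\in B_i(\nu)}(2p-1).
\]
Among the vectors over $n$, the value $\kappa$ is attained only by the vector $\nu_0$ with $B_1=\{1,\dots,r\}$ and $B_2=\{1,\dots,s\}$, and all other values are smaller. So there is a semistable representation $E$ of dimension $\nu_0$.

For $\pi(\nu)=n$, define $\hat\nu$ by
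\[
B_1(\hat\nu)=B_1(\nu_0)\sqcup(r+B_1(\nu)),\qquad B_2(\hat\nu)=B_2(\nu_0)\sqcup(s+B_2(\nu)).
\]
The map $\nu\mapsto\hat\nu$ is injective, and $e(\hat\nu)=e(\nu)+3\kappa$. Also, $\hat\nu=\nu_0+\nu'$ for some $\nu'$ in the $W$-orbit of $\nu$. The morphism $M\mapsto E\oplus M$ between the semistable stacks pulls tautological Chern classes back to tautological Chern classes. By (Q1) it is surjective on cohomology, so $P_{\hat\nu}-P_\nu\geq0$. Summing over $\nu$ gives the last claim.
\end{proof}

In particular $\Omega_1\neq0$, so $b_1(n)$ has a positive value at $v=1$.

Write $F\succeq F'$ if $(F-F')/(1-v^{-1})\geq0$. This relation is preserved by sums and by multiplication with series that are $\geq0$, and $v^i\succeq v^j$ for $i\geq j$. It remains to prove
\begin{align}\label{eq:goal}
V_2\succeq\psi^2V_1.
\end{align}
Indeed, $V_2-\psi^2V_1$ has only even exponents, so \eqref{eq:goal} gives $(V_2-\psi^2V_1)/\br{1}\geq0$. Then $b_2(n)/\sigma\geq0$ by \eqref{eq:b12}.

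\subsection{The case $r,s\geq2$}
First we show that $\kappa\geq w$. The numbers $x_1=r/(\ell_1s)$ and $x_2=s/(\ell_2r)$ are at most $1/2$, so $x_1+x_2\leq\frac12+2x_1x_2$. Thus
\[
\kappa/w=rs(1-x_1-x_2)\geq rs\Bigl(\frac12-\frac{2}{\ell_1\ell_2}\Bigr).
\]
Since $r$ and $s$ are coprime, $rs\geq6$, which suffices for $\ell_1\ell_2\geq6$. If $\ell_1\ell_2=5$, one of $r,s$ is at least twice the other, so $rs\geq10$, which suffices again. The case $\ell_1=\ell_2=2$ does not occur, because it forces $n=(1,1)$.

Write $V_1=v^\kappa\sum_ih_1(i)t^i$ and $V_2=v^{4\kappa}\sum_ih_2(i)t^i$. The series $A_1^2-\psi^2A_1$ has degree less than $2\kappa$ in $v$. So Lemma \ref{lem:lead} gives $h_2(i)\geq h_1(i)$ for $i\leq\kappa$. Since $\Omega_2\geq0$, we also have $h_2(i+w)\geq h_2(i)$ for all $i$.

Let $\Omega_1=v^{\kappa+w}f(t)$. Then $f=\sum f_it^i$ is palindromic of degree $\kappa+w$. Let $f^\circ$ be its part of degree at most $\kappa$. The two inequalities above give $\sum h_2(i)t^i-f^\circ/(1-t^w)\geq0$. So \eqref{eq:goal} follows from
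\[
(1+t^w)f^\circ(t)\succeq t^\kappa f(t^2).
\]
For $i\leq\kappa$, the term $f_it^{\kappa+2i}$ is dominated by the term $f_it^i$ of $f^\circ$. For $i>\kappa$, put $i'=\kappa+w-i<w\leq\kappa$. Then $f_it^{\kappa+2i}$ is dominated by the term $f_{i'}t^{w+i'}$ of $t^wf^\circ$. No term is used twice, so the claim holds.

\subsection{The case $\min(r,s)=1$}
Exchanging $e_1$ and $e_2$ by an anti-isomorphism if necessary, we may assume that $s=1$. Then \eqref{eq:goal} follows from
\begin{align}\label{eq:goal2}
(v^w+v^{-w})\,\Omega_2\succeq\psi^2\Omega_1.
\end{align}
The semistable dimension vectors over $n$ have entry 1 at $r$ sources and at one sink, and each has $\Omega_\nu=1$. Let $\nu$ be a sum of two of them with $\chi(\nu,\nu)=0$. By (Q1), the coefficient of $y^\nu$ in $\log g'_n$ is $1+O(v^{-2w})$. By (Q2), $\Omega_\nu-(v^w+v^{-w})\geq0$.

Let $m_\lambda^{(i)}$ be the monomial symmetric polynomial in $\alpha_{i1},\dots,\alpha_{i\ell_i}$. In the comparisons below we deal with one alphabet at a time and drop the index $i$. We renumber its $\ell$ letters increasingly, so that consecutive letters have the ratio $\eta=v^{2d}$ and $\eta^\ell=v^{2w}$. For $S\subset\{1,\dots,\ell\}$, let $\alpha^S$ be the product of the letters in $S$.

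\smallskip
(a). \emph{Suppose that $\ell_2\geq2$.} The vectors of shape $(2^{r-1}1^2;1^2)$ have $\chi=0$. We have $\psi^2\Omega_1=m^{(1)}_{2^r}m^{(2)}_{2}$. So \eqref{eq:goal2} follows by multiplying two instances of
\[
(v^w+v^{-w})\,m_{2^{k-1}1^2}\succeq m_{2^k}\qquad(1\leq k<\ell).
\]
To prove this, let $S$ be a $k$-subset other than $S_0=\{1,\dots,k\}$. Obtain a $k$-subset $S'$ by lowering one element of $S$ by 1. Then $v^w\alpha^S\alpha^{S'}\succeq(\alpha^S)^2$, and the multiset $S+S'$ determines $S$. For $S_0$, obtain $S'$ by replacing $1$ with $\ell$. Then $v^{-w}\alpha^{S_0}\alpha^{S'}\succeq(\alpha^{S_0})^2$. In both cases the ratio of the two sides is $v^{w-2d}$, and no term is used twice.

\smallskip
(b). \emph{Suppose that $\ell_2=1$.} Then $\ell=\ell_1\geq5$ and $2\leq r\leq\ell/2$. The vectors of shape $(2^{r-2}1^4;2)$ have $\chi=0$. So it suffices to prove
\begin{align}\label{eq:goal3}
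(\eta^\ell+2)\,m_{2^{r-2}1^4}\succeq m_{2^r}.
\end{align}

Let $\ell\geq6$. From an $r$-subset $S$, form three subsets $S'$ by replacing its two smallest elements with two of the three largest elements of its complement. The sum of the elements drops by at most
\[
(\ell-r+1)+(\ell-r+2)-(\ell-r-1)-(\ell-r-2)=6\leq\ell.
\]
For each $S'$, dominate one third of $(\alpha^S)^2$ by one third of $\eta^\ell\alpha^S\alpha^{S'}$ if the sum drops, and by one third of $\alpha^S\alpha^{S'}$ otherwise. A multiset of shape $2^{r-2}1^4$ comes from six ordered pairs $(S,S')$, and the sum drops for at most three of them. So its two terms on the left of \eqref{eq:goal3} are used with total weights at most 1 and 2.

Finally, let $\ell=5$, so that $r=2$. The exponents of $\eta$ on the right of \eqref{eq:goal3} are
\[
6,\ 4,\ 2,\ 2,\ 0,\ 0,\ -2,\ -2,\ -4,\ -6,
\]
while the ten largest exponents on the left are
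\[
7,\ 6,\ 5,\ 4,\ 3,\ 2,\ 2,\ 1,\ 1,\ 0.
\]
This proves \eqref{eq:goal3} and completes the proof of Lemma \ref{lem:double}. \qed

\end{document}
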